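\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\proofpart}[2]{\par\addvspace{\medskipamount}\noindent\emph{Step #1: #2}\par\nobreak\addvspace{\smallskipamount}\noindent\ignorespaces}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\conj}[1]{\overline{#1}}
\renewcommand\Re{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{\textbf{A Beurling theorem for the predual of the Bloch space}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We describe all closed shift invariant subspaces of the space $W^1$ of analytic functions with area integrable derivative, and hence all weak-star closed invariant subspaces of the backward shift in the Bloch space. Every shift invariant subspace of $W^1$ has a single generator, and the non-zero ones are in bijection with the saturated solutions of the conformally invariant equation $u\Delta u=\big(|\nabla u|-(1-|z|^2)^{-1}\big)_+^2$. The same equation characterizes the cyclic vectors, the zero sets and the inner divisors of $W^1$, as well as the inner functions which are cyclic for the backward shift in the Bloch space. We also show that a non-zero invariant subspace of $W^1$ may contain no bounded function other than zero, and that two of them may meet trivially.
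\end{abstract}

\maketitle

\section{Introduction}
\noindent
We write $\D$ for the unit disc, $\T$ for its boundary, $dA$ for area measure and $dm$ for normalized Lebesgue measure on $\T$. The Bloch space $\B$ consists of the analytic functions $b$ in $\D$ for which
\[
\|b\|_*:=2\sup_{z\in\D}(1-|z|^2)|b'(z)|<\infty,
\]
and the Sobolev space $W^1$ of the analytic functions $f$ in $\D$ for which
\[
\|f\|_{W^1}:=|f(0)|+\int_\D|f'|\,dA<\infty .
\]
The space $W^1$ is contained in the Hardy space $H^1$, the polynomials are dense in it, and its dual is $\B$ under the Cauchy pairing
\[
\langle f,b\rangle=\lim_{r\to1^-}\int_\T f(r\zeta)\conj{b(r\zeta)}\,dm(\zeta),
\]
see \cite{ACP}. The shift $M_zf=zf$ and the backward shift $Lf=(f-f(0))/z$ act on both spaces and are adjoint to each other. The Bloch space therefore carries two invariant subspace problems.

The first concerns $M_z$ on $\B$, or equivalently $L$ on $W^1$. It goes back to \cite{AFS} and \cite{BS}. Limani and Nicolau \cite{LN} related it to the presence of $W^1$-functions in model spaces, and used singular inner functions belonging to $W^1$ to show that the Korenblum--Roberts Theorem fails in $\B$. Biehler \cite{Bi} then found weak-star closed $M_z$-invariant subspaces of arbitrary index.

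The second concerns $L$ on $\B$, or equivalently $M_z$ on $W^1$, and it is this problem that we solve here. From now on, an \emph{invariant subspace} is a closed $M_z$-invariant subspace of $W^1$. The smallest one containing $f$ is denoted by $[f]$, and $f$ is \emph{cyclic} if $[f]=W^1$. In $H^2$ the corresponding questions are settled by Beurling's Theorem and by the work of Douglas, Shapiro and Shields \cite{DSS}. The backward shift on Bergman and Besov spaces was studied by Aleman, Richter and Ross \cite{ARR}. In the Dirichlet space every invariant subspace is generated by a multiplier \cite{RS}, but the conjectured description of the cyclic vectors was recently disproved \cite{CFG}. Two of the usual tools are missing in $W^1$. One cannot divide by inner functions, as Vinogradov showed \cite{Vi}, and we shall see that one cannot reduce matters to bounded functions either.

Our description is in terms of the equation
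\begin{equation}\label{PDE}
u\,\Delta u=\big(|\nabla u|-\rho\big)_+^2,\qquad \rho(z):=\frac1{1-|z|^2},
\end{equation}
which is invariant under the automorphisms of $\D$. Where $u$ obeys the Bloch bound $|\nabla u|\le\rho$, it says that $u$ is harmonic. Where the gradient is much larger, it is close to saying that $\log u$ is harmonic.

We consider functions $u:r\D\to[1,\infty]$, $0<r\le1$, of the form $u=e^Y/|h|$, where $h\not\equiv0$ is analytic, $Y$ is real and $C^1$, and $Y$ is $C^2$ off the zeros of $h$. The zeros of $h$ are the \emph{poles} of $u$. Zeros and poles are always counted with multiplicity. Such a function is a \emph{solution} if \eqref{PDE} holds off its poles, a \emph{subsolution} if it holds there with $\ge$, and a \emph{supersolution} if it holds there with $\le$. The domain is $\D$ unless another is specified. We say that a function $v$ in $\D$ has \emph{boundary value} $c$ if $v(r\,\cdot)\to c$ in measure on $\T$ as $r\to1$. A solution $u$ is \emph{saturated} if
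\begin{enumerate}
\item[(a)] $u$ has boundary value $1$, and
\item[(b)] every subsolution $v$ with boundary value $1$ for which $v/u$ is bounded satisfies $v\le u$.
\end{enumerate}
Let $P$ denote the Poisson integral. For $f\in W^1$ and $z\in\D$ put
\[
Vf(z)=\frac1\pi\int_\D\log\left|\frac{1-\conj wz}{z-w}\right|\frac{|f'(w)|}{1-|w|^2}\,dA(w),\qquad Nf(z)=P(|f|)(z)+Vf(z),
\]
and associate with each subsolution $u$ the set
\[
\M(u)=\{f\in W^1:\ |f|\,u\le Nf\ \text{ off the poles of } u\}.
\]
Our main result reads as follows.

\begin{thm}\label{THM:main}
The map $u\mapsto\M(u)$ is an order reversing bijection from the saturated solutions of \eqref{PDE} onto the non-zero invariant subspaces of $W^1$. Moreover:
\begin{enumerate}
\item[(i)] Every invariant subspace is of the form $[f]$.
\item[(ii)] There is an absolute constant $C$ such that every saturated solution $u$ satisfies
\[
u(z)\le\inf\{Nf(z):\ f\in\M(u),\ f(z)=1\}\le Cu(z),\qquad z\in\D .
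\]
\end{enumerate}
\end{thm}

To compare this with Beurling's Theorem, replace $\rho$ by $0$. The saturated solutions are then the functions $1/|\Theta|$ with $\Theta$ inner, and the inequality $|f|/|\Theta|\le P(|f|)$ describes $\Theta H^1$. The term $\rho$ produces solutions of another kind. If $\mu$ is a positive singular Zygmund measure of small enough Zygmund norm, then $|\nabla P(\mu)|\le\rho$ by \cite{DuSS}, so $u=1+P(\mu)$ is a solution. By Lemma \ref{L:Mu} below, a function in $W^1$ which is continuous up to $\T$ lies in $\M(u)$ exactly when it vanishes on the support of $\mu$. The solution $1+P(\mu)/2$ defines the same subspace, which is why saturation is needed.

To state the dual result, let $u$ be a solution and denote by $\E(u)$ the set of $b\in\B$ for which there is a meromorphic function $\Psi$ in $\D$ such that $\Psi-\conj b$ has boundary value $0$ and $(\Psi-\conj b)/u$ is bounded. Thus $\conj{\Psi(1/\conj z)}$ is a pseudocontinuation of $b$, in the sense of convergence in measure, whose size is controlled by $u$.

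\begin{cor}\label{COR:back}
The proper weak-star closed $L$-invariant subspaces of $\B$ are precisely the spaces $\{\psi\in\B:\ z\psi\in\E(u)\}$, where $u$ is a saturated solution. The subspace determines $u$.
\end{cor}

The solution which corresponds to $[f]$ can be computed from $f$ by a monotone limit. For each $r<1$ such that $f$ has no zeros on $r\T$, let $u_{f,r}$ be the solution in $r\D$ whose poles are the zeros of $f$ in $r\D$ and which equals $Nf/|f|$ on $r\T$. We shall prove that it exists and is unique.

\begin{thm}\label{THM:cyclic}
Let $f\in W^1$, $f\not\equiv0$. As $r\to1$, the functions $u_{f,r}$ decrease to a saturated solution $u_f$, and $[f]=\M(u_f)$. In particular, $f$ is cyclic if and only if $u_{f,r}(0)\to1$.
\end{thm}

Rudin \cite{Ru} found a Blaschke product outside $W^1$, and this raises the question of which inner functions at least divide a non-zero function in $W^1$. The next result answers it. It is also the counterpart for the backward shift of the problem of describing the cyclic inner functions in $\B$. Saturation plays no role here.

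\begin{thm}\label{THM:inner}
For an inner function $\Theta$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\Theta H^1\cap W^1\ne\{0\}$.
\item[(ii)] $\Theta$ is not weak-star cyclic for the backward shift in $\B$.
\item[(iii)] There is a solution $u\ge1/|\Theta|$.
\item[(iv)] There is a supersolution $u\ge1/|\Theta|$.
\end{enumerate}
If $\Theta(0)\ne0$, they are also equivalent to the following.
\begin{enumerate}
\item[(v)] $\sup_rv_r(0)<\infty$. Here $r$ runs over the radii for which $\Theta$ has no zeros on $r\T$, and $v_r$ is the solution in $r\D$ whose poles are the zeros of $\Theta$ in $r\D$ and which equals $1/|\Theta|$ on $r\T$.
\end{enumerate}
\end{thm}

\begin{cor}\label{COR:zeros}
A sequence in $\D$ is the zero sequence of a non-zero function in $W^1$ if and only if it is the sequence of poles of a solution of \eqref{PDE}. Every subsequence of a zero sequence is a zero sequence.
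\end{cor}

These criteria are potential theoretic rather than metric. The closest precedents known to us concern the weighted Bergman space $A^2_1$ and the Gauss curvature equation. Kraus \cite{Kr} used that equation to characterize the zero sets, and Ivrii \cite{Iv1, Iv2} used its canonical solutions to parametrize the singly generated invariant subspaces.

Our last result shows how far the lattice of Theorem \ref{THM:main} is from those of the Hardy and Dirichlet spaces.

\begin{thm}\label{THM:generic}
\textup{(i)} For all $(f_1,f_2)$ in a dense $G_\delta$ subset of $W^1\times W^1$, the zero sequences of $f_1$ and $f_2$ are disjoint and no non-zero function in $W^1$ vanishes on their union. Hence $[f_1]\cap[f_2]=\{0\}$. The Blaschke factors $B_1,B_2$ of $f_1,f_2$ are not weak-star cyclic for $L$ in $\B$, but $B_1+B_2$ is.

\textup{(ii)} For all $f$ in a dense $G_\delta$ subset of $W^1$, no non-zero bounded function in $W^1$ vanishes on the zeros of $f$. Hence $[f]\cap H^\infty=\{0\}$, and $f$ is not a quotient of two bounded functions in $W^1$.
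\end{thm}

That a union of two zero sets need not be a zero set is known in Bergman spaces \cite{Ho} and in spaces defined by summability of Taylor coefficients \cite{AbCP}.

Section \ref{SEC:gen} contains the proof that invariant subspaces are singly generated, which does not use \eqref{PDE}. Section \ref{SEC:PDE} develops the properties of the equation and connects it with an extremal problem in $W^1$. Theorem \ref{THM:main}, Corollary \ref{COR:back} and Theorem \ref{THM:cyclic} are proved in Section \ref{SEC:Beurling}, and the remaining results in Section \ref{SEC:zeros}.

\section{Annihilators and generators}\label{SEC:gen}

Throughout, $X\lesssim Y$ means $X\le CY$ for an absolute constant $C$, and
\[
\varphi_a(z)=\frac{a-z}{1-\conj az},\qquad m_r(h)=\int_\T h(r\zeta)\,dm(\zeta).
\]
We shall use freely that $W^1$ is preserved by composition with automorphisms of $\D$, and by division by $z-a$ of functions vanishing at $a\in\D$.

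\subsection{Green potentials and pseudocontinuation}
Let $k$ be locally bounded in $\D$ with $(1-|w|)k(w)$ integrable. Its Green potential
\[
Gk(z)=\frac1{2\pi}\int_\D\log\frac1{|\varphi_w(z)|}\,k(w)\,dA(w)
\]
satisfies $\Delta Gk=-k$. Since $m_r(\log|\varphi_w|)=\log\max(r,|w|)$, dominated convergence gives
\begin{equation}\label{pot}
m_r(|Gk|)\to0,\qquad r\to1.
\end{equation}
This applies to $Vf=G(2\rho|f'|)$, which is $C^2$ because $\rho|f'|$ is locally Lipschitz. For fixed $z$, the map $f\mapsto Nf(z)$ is a continuous norm on $W^1$. Also $N(f\circ\varphi)=(Nf)\circ\varphi$ for every automorphism $\varphi$.

For $b\in\B$ consider the invariant subspace
\[
\K(b)=\{f\in W^1:\ \langle z^nf,b\rangle=0\ \text{ for all } n\ge1\}.
\]
A function $\psi\in\B$ annihilates $[f]$ if and only if $f\in\K(z\psi)$. By the Hahn--Banach Theorem, every invariant subspace is the intersection of the spaces $\K(b)$ which contain it. The idea of attaching a meromorphic function to an annihilator is classical, see \cite{DSS, ARR}. We need it together with a pointwise estimate.

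\begin{lemma}\label{L:ann}
Let $b\in\B$ and $f\in W^1$, $f\not\equiv0$.
\begin{enumerate}
\item[(i)] If $f\in\K(b)$, there is a meromorphic function $\Psi$ in $\D$ such that $f\Psi$ is analytic, $(f\Psi)(0)=\langle f,b\rangle$ and
\[
|f|\,|\Psi-\conj b|\le\|b\|_*Vf .
\]
The function $\Psi$ is the same for all non-zero $f\in\K(b)$.
\item[(ii)] If $\Psi$ is meromorphic, $f\Psi$ is analytic and $\liminf_{r\to1}m_r(|f|\,|\Psi-\conj b|)=0$, then $f\in\K(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T=G(4f'\conj{b'})$. Then $|T|\le\|b\|_*Vf$, and $K=f\conj b+T$ is harmonic. By \eqref{pot} we have $m_r(z^nK)\to\langle z^nf,b\rangle$ for $n\ge0$. Hence $K(0)=\langle f,b\rangle$, and $f\in\K(b)$ if and only if $K$ is analytic.

In (i) we take $\Psi=K/f$, so that $f(\Psi-\conj b)=T$. If $\Psi_1,\Psi_2$ correspond to $f_1,f_2$, the analytic function $F=f_1f_2(\Psi_1-\Psi_2)$ satisfies $|F|\le\|b\|_*(|f_2|Vf_1+|f_1|Vf_2)$. The Cauchy--Schwarz inequality and \eqref{pot} give $m_r(|F|^{1/2})\to0$, so $F=0$.

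In (ii), the function $K-f\Psi=T-f(\Psi-\conj b)$ is harmonic. The means of its modulus increase with $r$ and have lower limit $0$. Thus $K=f\Psi$ is analytic.
\end{proof}

Let $Z(M)$ denote the sequence of common zeros of a non-zero invariant subspace $M$.

\begin{cor}\label{C:div}
Let $f\in M$, $f\not\equiv0$. If $g\in W^1$ vanishes on $Z(M)$ and $g/f$ is bounded near $\T$, then $g\in M$.
\end{cor}

\begin{proof}
Let $M\subset\K(b)$. By Lemma \ref{L:ann}(i), the poles of $\Psi$ lie in $Z(M)$ and $m_r(|f|\,|\Psi-\conj b|)\to0$. Part (ii) then gives $g\in\K(b)$.
\end{proof}

\subsection{Removing zeros}
We replace Blaschke products by products of the type used by Horowitz \cite{Ho} and Luecking \cite{Lu} in Bergman spaces. Step 1 below follows their argument, and the additional work lies in estimating the derivative. For a Blaschke sequence $S$ with Blaschke product $B_S$, set
\[
D_S=B_S\exp\Big(\sum_{a\in S}q_a\Big),\qquad q_a(z)=\frac{1-|a|^2}{1-\conj az}=1-\conj a\varphi_a(z).
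\]

\begin{lemma}\label{L:Hor}
Let $f\in W^1$, $f\not\equiv0$, have zero sequence $Z$. There is $\Gamma\in L^1(\D,dA)$ such that $|(f/D_S)'|\le\Gamma$ for every subsequence $S$ of $Z$.
\end{lemma}

\begin{proof}
Write $g=f/D_S$ and $\tau=\sum_{a\in S}|q_a|^2$. We shall use the following two functions, which do not depend on $S$:
\[
A(z)=\exp\Big(\frac1\pi\int_\D\log|f\circ\varphi_z|\,dA\Big),\qquad
\Omega(z)=\frac1\pi\int_\D|f\circ\varphi_z-f(z)|\,dA .
\]
Jensen's inequality gives $A\le|f|+\Omega$.

\proofpart{1}{The size of $g$}
Put $\omega(t)=\log(1/t)-(1-t^2)/2$, which is decreasing and at least $(1-t^2)^2/4$ on $(0,1]$. Integrating Jensen's formula for $f\circ\varphi_z$ over the radius, we obtain
\begin{equation}\label{Jensen}
\log A(z)=\log|f(z)|+\sum_{a\in Z}\omega(|\varphi_a(z)|),\qquad z\notin Z .
\end{equation}
Since $2\Re q_a=(1-|a|^2)+(1-|\varphi_a|^2)+|z|^2|q_a|^2$, it follows that
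\begin{equation}\label{gsize}
|g(z)|\le A(z)\,e^{-|z|^2\tau(z)/2}.
\end{equation}
In particular, $g'$ is bounded in $\{|z|\le1/2\}$ independently of $S$. Let $\sigma=\sum_{a\in S}(1-|\varphi_a|^2)^2$. Then \eqref{Jensen} also gives $\sigma\le4\log(A/|f|)$, whence
\begin{equation}\label{sigma}
|f|\,\sigma\le4(A-|f|)\le4\Omega .
\end{equation}

\proofpart{2}{The size of $g'$}
Let $z=s\zeta$ with $\zeta\in\T$ and $s\ge1/2$. We claim that
\begin{equation}\label{gder}
|g'(z)|\lesssim|f'(z)|+\rho(z)\Omega(z)+\int_0^s\frac{|f(z)-f(t\zeta)|+\Omega(t\zeta)}{(1-t)^2}\,dt .
\end{equation}
Suppose first that $A(z)\ge2|f(z)|$, so that $|f(z)|\le\Omega(z)$. If $|\varphi_z(w)|\le1/2$, then $|\varphi_w'|\lesssim|\varphi_z'|$ in $\D$, and therefore
\[
|g(w)|\le\frac1\pi\int_\D|f|\,|\varphi_w'|^2dA\lesssim\frac1\pi\int_\D|f\circ\varphi_z|\,dA\le2\Omega(z).
\]
Cauchy's estimate gives $|g'(z)|\lesssim\rho(z)\Omega(z)$.

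Suppose next that $A(z)<2|f(z)|$. As $\omega(1/4)>\log2$, we have $|\varphi_a(z)|>1/4$ for all $a\in Z$. From $D_S'/D_S=\sum_{a\in S}\varphi_a'q_a/\varphi_a$ and \eqref{gsize} we get
\[
|g'(z)|\le2|f'(z)|+8|f(z)|\,e^{-\tau(z)/8}\sum_{a\in S}\frac{(1-|a|^2)^2}{|1-\conj az|^3}.
\]
The inequality $|1-\conj at\zeta|\le|1-\conj az|+s-t$ shows that $|1-\conj az|^{-3}\lesssim\int_0^s|1-\conj at\zeta|^{-4}dt$. Hence the last sum is $\lesssim\int_0^s\sigma(t\zeta)(1-t)^{-2}dt$. For $0\le t\le s$ we have
\[
1-|\varphi_a(t\zeta)|^2\le2|q_a(t\zeta)|\le4|q_a(z)|,
\]
so $\sigma(t\zeta)\le16\tau(z)$. Together with \eqref{sigma}, this yields
\[
|f(z)|\,e^{-\tau(z)/8}\sigma(t\zeta)\lesssim|f(z)|\min(1,\sigma(t\zeta))\le|f(z)-f(t\zeta)|+4\Omega(t\zeta),
\]
and \eqref{gder} follows.

\proofpart{3}{Integrability}
Apply the inequality $\int_\D|F-F(0)|\,dA\lesssim\int_\D(1-|w|^2)|F'|\,dA$ to $F=f\circ\varphi_z$ and change variables. By the standard integral estimate \cite[Theorem 1.7]{HKZ},
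\[
\int_\D\rho\,\Omega\,dA\lesssim\int_\D|f'(w)|\int_\D\frac{(1-|w|^2)(1-|z|^2)}{|1-\conj zw|^4}\,dA(z)\,dA(w)\lesssim\int_\D|f'|\,dA .
\]
By Fubini's Theorem, the integral over $0<s<1$ of the last term in \eqref{gder} is at most
\[
\int_0^1|f'(t\zeta)|\,dt+\int_0^1\frac{\Omega(t\zeta)}{1-t}\,dt,
\]
which is integrable in $\zeta$. So the right hand side of \eqref{gder} is integrable, and it does not depend on $S$.
\end{proof}

\subsection{A single generator}
A random element of an invariant subspace has the right boundary behavior but may have too many zeros. Lemma \ref{L:Hor} lets us remove them.

\begin{prop}\label{P:single}
Every non-zero invariant subspace $M$ is of the form $[g]$.
\end{prop}

\begin{proof}
Choose non-zero $f_j\in M$, $j\ge1$, with dense linear span and $\|f_j\|_{W^1}\le2^{-j}$. The function $W=\sum_jVf_j$ is a Green potential, so there are radii $r_k\to1$ with $\sum_km_{r_k}(W)<\infty$. Let $\lambda_j$ be independent and uniformly distributed in $\D$, and put $\phi=\sum_j\lambda_jf_j$. Then $\phi\in M$ and $V\phi\le W$. If $f_j(z)\ne0$, integrating first in $\lambda_j$ gives
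\[
\mathbb E\,\frac{|f_j(z)|}{|\phi(z)|}\le\sup_{c\in\C}\frac1\pi\int_\D\frac{dA(\lambda)}{|\lambda-c|}=2 .
\]
Hence $\sum_km_{r_k}(W|f_j/\phi|)$ has finite expectation, and we can fix $\phi\not\equiv0$ such that
\begin{equation}\label{random}
\lim_{k\to\infty}m_{r_k}(W|f_j/\phi|)=0\qquad\text{for all } j .
\end{equation}

Let $S$ consist of the zeros of $\phi$ in excess of $Z(M)$, let $S_n$ be finite subsequences increasing to $S$, and put $g=\phi/D_S$. By Lemma \ref{L:Hor} and dominated convergence,
\[
\phi/D_{S_n}\to g\qquad\text{and}\qquad D_{S_n}g=\phi/D_{S\setminus S_n}\to\phi\qquad\text{in } W^1 .
\]
Corollary \ref{C:div} shows that $\phi/D_{S_n}\in M$, so $g\in M$. Each $D_{S_n}$ is analytic in a neighborhood of $\conj\D$, so $D_{S_n}g\in[g]$ and hence $\phi\in[g]$.

Suppose that $g\in\K(b)$, and let $\Psi$ be given by Lemma \ref{L:ann}. Its poles lie in the zero sequence of $g$, which is $Z(M)$, so each $f_j\Psi$ is analytic. Since $\phi\in\K(b)$, we also have $|\Psi-\conj b|\le\|b\|_*W/|\phi|$. Now \eqref{random} and Lemma \ref{L:ann}(ii) give $f_j\in\K(b)$ for all $j$. Thus $M\subset[g]$.
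\end{proof}

\section{The equation and $W^1$}\label{SEC:PDE}

\subsection{Subsolutions}
The following computation is the origin of \eqref{PDE}. Let $u>0$ be $C^2$ near a point, let $f$ be analytic and non-zero there, and put $\eta=\nabla\log|f|$. Then
\[
\Delta(|f|u)+2\rho|f'|=|f|\big(\Delta u+2\eta\cdot\nabla u+u|\eta|^2+2\rho|\eta|\big).
\]
The vector $\eta$ can be prescribed at the point, and the minimum of the bracket over $\eta$ is $\Delta u-(|\nabla u|-\rho)_+^2/u$. Therefore
\begin{equation}\label{test}
u\Delta u\ge(|\nabla u|-\rho)_+^2\quad\Longleftrightarrow\quad\Delta(|f|u)\ge-2\rho|f'|\ \text{ for all such } f .
\end{equation}

\begin{lemma}\label{L:sub}
Let $0<r\le1$.
\begin{enumerate}
\item[(i)] If $u$ is a subsolution in $r\D$ and $f\in W^1$ vanishes at its poles, then $|f|u-Vf$ is subharmonic in $r\D$.
\item[(ii)] If $\Psi$ is meromorphic in $r\D$ and $\|b\|_*\le1$, then $(1+|\Psi-\conj b|^2)^{1/2}$ is a subsolution in $r\D$ with the same poles as $\Psi$.
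\end{enumerate}
\end{lemma}

\begin{proof}
In (i) we may assume $f\not\equiv0$. The function is subharmonic off the zeros of $f$ by \eqref{test}, and it extends continuously to these isolated points.

In (ii), write $U=\Psi-\conj b$. If the zeros of the analytic function $h$ are the poles of $\Psi$, then $|h|^2+|hU|^2$ is smooth and positive, so our function has the required form. Given $f$ as in \eqref{test}, the $\C^2$-valued function $F=(f,fU)$ satisfies, by convexity of the norm,
\[
\Delta|F|\ge-|\Delta F|=-4|f'|\,|b'|\ge-2\rho|f'| .\qedhere
\]
\end{proof}

\begin{lemma}\label{L:Mu}
Let $u$ be a subsolution. A function $f\in W^1$ belongs to $\M(u)$ if and only if it vanishes at the poles of $u$ and $m_r(|f|(u-1))\to0$ as $r\to1$. The set $\M(u)$ is an invariant subspace.
\end{lemma}

\begin{proof}
If $f\in\M(u)$, then $|f|u$ is locally bounded, and
\[
m_r(|f|(u-1))\le\|f\|_{H^1}-m_r(|f|)+m_r(Vf)\to0 .
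\]
Conversely, the two conditions imply that $(|f|u-Nf)_+$ is a subharmonic function whose means tend to $0$, because it is at most $|f|(u-1)$. So it vanishes. This description shows that $\M(u)$ is linear and $M_z$-invariant, and the definition shows that it is closed.
\end{proof}

\subsection{The Dirichlet problem}
In terms of $\log u$, equation \eqref{PDE} reads
\begin{equation}\label{logPDE}
\Delta\log u+H(\rho/u,\nabla\log u)=0,\qquad H(\lambda,\xi):=|\xi|^2-(|\xi|-\lambda)_+^2,
\end{equation}
with $\ge$ for subsolutions and $\le$ for supersolutions. The function $H$ is non-decreasing in $\lambda\ge0$, is $2\lambda$-Lipschitz in $\xi$, and satisfies $0\le H\le2\lambda|\xi|$. It follows that if $u$ is a supersolution, then so is $Cu$ for $C\ge1$, and $\log u$ is a non-negative superharmonic function. By the Riesz decomposition, the poles of a supersolution $u$ in $\D$ are the zeros of a Blaschke product $B$, and $u\ge1/|B|$.

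\begin{lemma}[Comparison principle]\label{L:comp}
Let $r<1$, and let $v$ be a subsolution and $u$ a supersolution in $r\D$. If the poles of $v$ are among those of $u$ and $\limsup_{|z|\to r}v(z)/u(z)\le1$, then $v\le u$.
\end{lemma}

\begin{proof}
The quotient $v/u$ extends continuously to $r\D$. Suppose that the open set $O=\{v/u>1\}$ is not empty. The function $w=\log(v/u)$ is $C^1$ in $O$, and off the poles \eqref{logPDE} gives
\[
\Delta w\ge H(\rho/u,\nabla\log u)-H(\rho/u,\nabla\log v)\ge-2\rho|\nabla w| .
\]
The set where $w$ attains its maximum is compact. Let $z_0$ be a point of largest modulus in it. There is a small open disc in $O$, with $z_0$ on its boundary, which contains no poles and in which $w<w(z_0)$. Hopf's boundary point lemma \cite[Lemma 3.4]{GT} gives $\nabla w(z_0)\ne0$. This is impossible at an interior maximum.
\end{proof}

We shall use two standard estimates for functions $Y\in W^{2,4}$ in a disc which satisfy
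\begin{equation}\label{lingrowth}
|\Delta Y|\le C(1+|\nabla Y|).
\end{equation}
Such a function solves a linear equation $\Delta Y+c\cdot\nabla Y=e$ with $|c|,|e|\le C$. Hence its $W^{2,4}$-norm in a smaller disc is bounded in terms of $C$, $\sup|Y|$ and the discs \cite[Theorem 9.11]{GT}. If $Y$ vanishes on the boundary, its $W^{2,4}$-norm in the whole disc is bounded in terms of $C$ and the disc alone \cite[Theorems 9.1 and 9.13]{GT}. Recall that $W^{2,4}\subset C^{1,1/2}$.

\begin{lemma}\label{L:Dir}
Let $r<1$, let $Z$ be a finite sequence in $r\D$, and let $g\ge1$ be a $C^2$ function on $r\T$. There is a unique solution in $r\D$ with poles $Z$ which extends continuously to $r\T$ with values $g$.
\end{lemma}

\begin{proof}
Uniqueness follows from Lemma \ref{L:comp}. Let $k$ be the product of the Blaschke product of $r\D$ with zeros $Z$ and the outer function of $r\D$ with modulus $1/g$. Then $|k|\le1$ and $k'$ is bounded. For real $Y\in C^1(\conj{r\D})$, let $\mathcal TY\in W^{2,4}(r\D)$ vanish on $r\T$ and satisfy
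\[
-\Delta\mathcal TY=H\big(\rho|k|e^{-Y_+},\,\nabla Y-\nabla\log|k|\big).
\]
The right hand side lies between $0$ and $2\rho(|\nabla Y|+|k'|)$. By dominated convergence it depends continuously on $Y$ as an element of $L^4$. So $\mathcal T$ is a continuous compact map of $C^1(\conj{r\D})$ into itself. The solutions of $Y=t\mathcal TY$, $0\le t\le1$, satisfy \eqref{lingrowth} with a fixed constant and are therefore bounded in $C^1$. The Leray--Schauder Theorem \cite[Theorem 11.3]{GT} provides a fixed point $Y$. It is superharmonic, hence non-negative. Off $Z$ its Laplacian is locally H\"older continuous, so it is $C^2$ there. The function $u=e^Y/|k|$ is the required solution.
\end{proof}

\subsection{A duality principle}
Lemma \ref{L:sub}(ii) turns Bloch functions into subsolutions. The next result goes in the opposite direction, and it also produces analytic functions from solutions.

\begin{prop}\label{P:dual}
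Let $9/10\le r<1$. Let $u$ be a solution in $r\D$ which extends continuously to $r\T$ with finite values, and whose sequence of poles $Z$ does not contain $0$. Put
\[
\delta=\inf\Big\{m_r(|F|u)+\int_{r^2\D}|F'|\,dA\Big\},
\]
the infimum being over the polynomials $F$ which vanish on $Z$ and satisfy $F(0)=1$. Then
\[
u(0)\lesssim\delta\lesssim u(0).
\]
Moreover, there are $b\in\B$ and a meromorphic function $\Psi$ in $r\D$ such that
\[
b(0)=0,\qquad\|b\|_*\lesssim1,\qquad\Psi(0)=\delta,\qquad|\Psi-\conj b|\lesssim u\ \text{ in } r\D .
\]
\end{prop}

\begin{proof}
Note that $Z$ is finite.

\proofpart{1}{The lower bound}
For $F$ as in the statement, Lemma \ref{L:sub}(i) gives
\[
u(0)\le m_r(|F|u)+VF(0)-m_r(VF)=m_r(|F|u)+\frac1\pi\int_{r\D}\log\frac r{|w|}\,\rho\,|F'|\,dA .
\]
The part of the integral over $r^2\D$ is $\lesssim\int_{r^2\D}|F'|\,dA$. Indeed, $\rho(w)\log(1/|w|)$ is bounded for $|w|\ge1/2$, and $\sup_{|w|\le1/2}|F'|\lesssim\int_{r^2\D}|F'|\,dA$. For $r^2<s<r$, Cauchy's formula gives $(r-s)m_s(|F'|)\lesssim m_r(|F|)$. Since $\int_{r^2}^r\rho(s)\,ds\le1$, the remaining part is $\lesssim m_r(|F|)\le m_r(|F|u)$. Thus $u(0)\lesssim\delta$.

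\proofpart{2}{Construction of $b$ and $\Psi$}
By the Hahn--Banach Theorem there are measurable functions $k$ on $r\T$ and $\beta$ on $r^2\D$, with $|k|\le u$ and $|\beta|\le1$, such that
\[
\delta F(0)=m_r(Fk)+\int_{r^2\D}F'\beta\,dA
\]
for all polynomials $F$ vanishing on $Z$. The functional $f\mapsto r^2\int_\D f'(w)\beta(r^2w)\,dA(w)$ has norm at most $1$ on $W^1$ and annihilates the constants. It is therefore given by some $b\in\B$ with $b(0)=0$ and $\|b\|_*\le C_0$, where $C_0\ge1$ is absolute. Applying it to $F(r^2z)$, we find that $\int_{r^2\D}F'\beta\,dA=m_r(F\conj b)$. Hence
\[
\delta F(0)=m_r\big(F(k+\conj b)\big).
\]
Let $h$ be a polynomial with zero sequence $Z$, and take $F=z^nh$, $n\ge0$. We see that $h(k+\conj b)$ is the boundary function of a bounded analytic function in $r\D$ whose value at the origin is $\delta h(0)$. Denote this function by $h\Psi$, and put $U=\Psi-\conj b$. Then $U(0)=\Psi(0)=\delta$.

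\proofpart{3}{The upper bound}
The function $U$ is the sum of a bounded harmonic function and a rational function with poles in $Z$, and its boundary values on $r\T$ are $k$. As $u$ is continuous on $r\T$, it follows that $\limsup_{|z|\to r}|U|/u\le1$. We apply Lemma \ref{L:comp} to the subsolution $(1+|U/C_0|^2)^{1/2}$ and the supersolution $\sqrt2\,u$. This gives $|U|\le\sqrt2\,C_0u$, and in particular $\delta\lesssim u(0)$.
\end{proof}

\section{The Beurling-type theorem}\label{SEC:Beurling}

\subsection{The spaces $\E(u)$}
We begin with a uniqueness property. Let $u,v$ be solutions, and let $\Phi$ be meromorphic in $\D$. Then
\begin{equation}\label{unique}
\Phi/(uv)\text{ is bounded and }\Phi\text{ has boundary value }0\quad\Longrightarrow\quad\Phi=0 .
\end{equation}
Indeed, the poles of $\Phi$ form a Blaschke sequence, and $m_r(\log^+|\Phi|)$ stays bounded as $r\to1$ because $\log(uv)$ is superharmonic. So $\Phi$ is of bounded type, and its radial limits vanish almost everywhere.

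Consequently, the function $\Psi$ in the definition of $\E(u)$ depends only on $b$, and not on $u$. We write $U_b=\Psi-\conj b$.

\begin{lemma}\label{L:E}
Let $u$ be a saturated solution and let $b\in\E(u)$, $\|b\|_*\le1$. Then $1+|U_b|^2\le u^2$ and $\M(u)\subset\K(b)$.
\end{lemma}

\begin{proof}
The inequality follows from Lemma \ref{L:sub}(ii) and saturation. It implies that $|U_b|\le(u-1)+\sqrt{2(u-1)}$. If $f\in\M(u)$, then $f\Psi$ is analytic, and $m_r(|fU_b|)\to0$ by Lemma \ref{L:Mu} and the Cauchy--Schwarz inequality. Now apply Lemma \ref{L:ann}(ii).
\end{proof}

\begin{lemma}\label{L:env}
If $u$ and $v$ are saturated solutions and $\E(u)\subset\E(v)$, then $u\le v$.
\end{lemma}

\begin{proof}
Let $z_0\in\D$ be any point which is not a pole of $u$. We shall find $b\in\E(u)$ with
\begin{equation}\label{env}
\|b\|_*\lesssim1,\qquad u(z_0)\lesssim1+|U_b(z_0)| .
\end{equation}
Lemma \ref{L:E}, applied to $v$, then gives $u\lesssim v$, and so $u\le v$ because $v$ is saturated.

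\proofpart{1}{A function of the right size}
We claim that there is $U=\Psi-\conj b$, with $\Psi$ meromorphic in $\D$, such that
\[
\|b\|_*\lesssim1,\qquad|U|\le C_1u,\qquad u(z_0)\lesssim|U(z_0)|,
\]
where $C_1$ is absolute. This claim concerns an arbitrary solution and is conformally invariant, so we may assume that $z_0=0$. Write $u=e^Y/|h|$, and apply Proposition \ref{P:dual} along radii $r\to1$ for which $r\T$ contains no poles. The resulting functions $b_r$ and $h\Psi_r$ are analytic and locally uniformly bounded. The claim follows from Montel's Theorem.

\proofpart{2}{Correcting the boundary values}
Let $R=\Re U$, so that $|R|\le2C_1$ on $\{u\le2\}$. Define
\[
s=\max(R-4C_1\log_2u,\,-2C_1)\ \text{ on }\{u<2\},\qquad s=-2C_1\ \text{ elsewhere in } \D.
\]
This function is continuous and $|s|\le2C_1$. It is subharmonic, since $\log u$ is superharmonic. Its least harmonic majorant $K_1$ satisfies $|K_1|\le2C_1$ and $m_r(K_1-s)\to0$. On $\{u<2\}$ we have $|R-s|\le4C_1\log_2u$. As $u$ has boundary value $1$, we conclude that $R-K_1$ has boundary value $0$.

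Treating the imaginary part in the same way, we obtain a harmonic function $K$ with $|K|\le4C_1$ such that $U-K$ has boundary value $0$. Write $K=k_1-\conj{k_2}$ with $k_1,k_2$ analytic. The gradient estimate for bounded harmonic functions gives $\|k_2\|_*\lesssim1$. Thus $b-k_2\in\E(u)$ and $U_{b-k_2}=U-K$, so $b-k_2$ satisfies \eqref{env}.
\end{proof}

\subsection{The solution generated by a function}

\begin{prop}\label{P:uf}
Let $f\in W^1$, $f\not\equiv0$.
\begin{enumerate}
\item[(i)] The functions $u_{f,r}$ decrease to a solution $u_f$ whose poles are the zeros of $f$. It is the largest subsolution $v$ with $f\in\M(v)$.
\item[(ii)] The solution $u_f$ is saturated.
\item[(iii)] $\E(u_f)=\{b\in\B:f\in\K(b)\}$ and $\M(u_f)=[f]$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The functions $u_{f,r}$ exist by Lemma \ref{L:Dir}. Lemma \ref{L:sub}(i) and the maximum principle give $|f|u_{f,r}\le Nf$ in $r\D$. By Lemma \ref{L:comp}, $u_{f,r}$ decreases with $r$ and majorizes every subsolution $v$ with $f\in\M(v)$. It remains to check that the limit is a solution with the stated poles.

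The functions $Y_r=\log(|f|u_{f,r})$ belong locally to $W^{2,4}$, are superharmonic, and satisfy $\log|f|\le Y_r\le\log Nf$. The minimum principle, used on circles without zeros of $f$, shows that they are locally uniformly bounded. Moreover,
\[
0\le-\Delta Y_r=H\big(\rho|f|e^{-Y_r},\nabla Y_r-\nabla\log|f|\big)\le2\rho e^{-Y_r}\big(|f|\,|\nabla Y_r|+|f'|\big).
\]
So \eqref{lingrowth} holds locally, uniformly in $r$, and $Y_r$ converges locally in $C^1$ to a function $Y\in C^{1,1/2}_{\rm loc}$ satisfying the same equation. As before, $Y$ is $C^2$ off the zeros of $f$. Thus $u_f=e^Y/|f|$ is a solution.

(ii) Since $1\le u_f\le Nf/|f|$, the solution $u_f$ has boundary value $1$ by \eqref{pot}. Let $v\le Cu_f$ be a subsolution with boundary value $1$. Then $f$ vanishes at the poles of $v$, and
\[
|f|(v-1)\le|f|\min(v-1,C)+C|f|(u_f-1).
\]
The means of the first term tend to $0$ because the functions $f(r\,\cdot)$ are uniformly integrable. Those of the second do so by Lemma \ref{L:Mu}. Hence $f\in\M(v)$, and $v\le u_f$ by (i).

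(iii) Let $f\in\K(b)$ with $\|b\|_*\le1$, and let $U=\Psi-\conj b$ be given by Lemma \ref{L:ann}. Then $|U|\le Vf/|f|$, so $U$ has boundary value $0$. The subsolution $v=(1+|U|^2)^{1/2}$ satisfies $|f|v\le|f|+Vf\le Nf$. Hence $v\le u_f$, and $b\in\E(u_f)$.

Conversely, if $b\in\E(u_f)$, then $f\in\M(u_f)\subset\K(b)$ by Lemma \ref{L:E}. This proves the first identity. It also shows that every $\K(b)$ which contains $f$ contains $\M(u_f)$, so $\M(u_f)\subset[f]$. The reverse inclusion follows from Lemma \ref{L:Mu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:cyclic}]
Only the last assertion remains. If $u_f(0)=1$, then $u_f\equiv1$ by the minimum principle, and $[f]=\M(1)=W^1$. If $f$ is cyclic, then $1\in\M(u_f)$. So $u_f$ has no poles and $m_r(u_f-1)\to0$. Since $u_f$ is subharmonic by \eqref{PDE}, we get $u_f\equiv1$.
\end{proof}

\subsection{Every saturated solution occurs}

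\begin{prop}\label{P:onto}
Every saturated solution $u$ equals $u_f$ for some non-zero $f\in W^1$.
\end{prop}

\begin{proof}
The set $\E(u)$ is a linear space containing the constants. We check that it is weak-star closed, $L$-invariant and proper.

By the Krein--Smulian Theorem and the separability of $W^1$, closedness may be tested on sequences $b_n\in\E(u)$ with $\|b_n\|_*\le1$ which converge locally uniformly to some $b$. Lemma \ref{L:E} gives $|U_{b_n}|\le(u^2-1)^{1/2}$. By Montel's Theorem there is a meromorphic $\Psi$ with $|\Psi-\conj b|\le(u^2-1)^{1/2}$. The right hand side has boundary value $0$, so $b\in\E(u)$.

If $b\in\E(u)$ and $U_b=\Psi-\conj b$, then
\[
z\big(\Psi-\conj{b(0)}\big)-\conj{Lb}=zU_b-(1-|z|^2)\conj{Lb}.
\]
The last term is bounded and tends to $0$ as $|z|\to1$. Hence $Lb\in\E(u)$.

Let $a\in\D\setminus\{0\}$ not be a pole of $u$, and let $b=1/(1-\conj az)$. If $b$ belonged to $\E(u)$, then \eqref{unique} applied to $(z-a)\Psi-z$ would give $\Psi=z/(z-a)$. But then $U_b/u$ would be unbounded near $a$. So $\E(u)\ne\B$.

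It follows that $\E(u)$ is the annihilator of a non-zero invariant subspace whose elements vanish at the origin. By Proposition \ref{P:single}, this subspace is $[zf]$ for some non-zero $f\in W^1$. Therefore
\[
\E(u)=\{b\in\B:f\in\K(b)\}=\E(u_f),
\]
and Lemma \ref{L:env} gives $u=u_f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main}]
Part (i) is Proposition \ref{P:single}. Together with Propositions \ref{P:uf} and \ref{P:onto}, it shows that $u\mapsto\M(u)$ maps the saturated solutions onto the non-zero invariant subspaces. Let $u=u_f$ and $v$ be saturated. If $v\le u$, then clearly $\M(u)\subset\M(v)$. If $\M(u)\subset\M(v)$, then $f\in\M(v)$, and $v\le u$ by Proposition \ref{P:uf}(i). So the map is an order reversing bijection.

In (ii) the first inequality is immediate, and all terms are infinite at a pole. Proposition \ref{P:uf}(i) shows that $u_f\circ\varphi=u_{f\circ\varphi}$ for every automorphism $\varphi$. Since also $\M(u\circ\varphi)=\M(u)\circ\varphi$, we may assume that $z=0$ and $f(0)\ne0$, where $u=u_f$. Let $\delta$ be the infimum. The functional $g\mapsto\delta g(0)$ on $[f]$ is bounded by $Ng(0)\lesssim\|g\|_{W^1}$. It is therefore represented by some $b\in\B$ with $|b(0)|+\|b\|_*\lesssim1$. Then $f\in\K(b)$, and the function $\Psi$ of Lemma \ref{L:ann} satisfies $\Psi(0)=\delta$. The proof of Proposition \ref{P:uf}(iii) gives $|\Psi-\conj b|\le\|b\|_*u$. Hence $\delta\lesssim u(0)$.
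\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:back}]
Taking annihilators is a bijection from the non-zero invariant subspaces onto the proper weak-star closed $L$-invariant subspaces of $\B$. A function $\psi$ annihilates $\M(u_f)=[f]$ if and only if $f\in\K(z\psi)$, that is, if and only if $z\psi\in\E(u_f)$.
\end{proof}

\section{Inner divisors and zero sets}\label{SEC:zeros}

\subsection{A characterization of inner divisors}

\begin{proof}[Proof of Theorem \ref{THM:inner}]
A function $f\in W^1$ annihilates $L^n\Theta$ for all $n\ge0$ if and only if $f\conj\Theta\in zH^1$. So (i) and (ii) are equivalent.

Assume (i), and let $f\in\Theta H^1\cap W^1$ be non-zero. The function $1/|\Theta|$ is a subsolution by \eqref{logPDE}, and $|f/\Theta|\le P(|f|)\le Nf$. Hence $u_f\ge1/|\Theta|$ by Proposition \ref{P:uf}(i). This proves (iii), which trivially implies (iv). If $\Theta(0)\ne0$, we may divide $f$ by a power of $z$ and assume that $f(0)\ne0$. Lemma \ref{L:comp} then gives $v_r(0)\le u_f(0)<\infty$, which is (v).

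Assume that $\Theta(0)\ne0$ and that (v) holds. For radii $r\to1$, Proposition \ref{P:dual} provides polynomials $F_r$ such that $F_r(0)=1$, the quotient $F_r/\Theta$ is analytic in $\conj{r\D}$, and
\[
\sup_r\Big(m_r(|F_r/\Theta|)+\int_{r^2\D}|F_r'|\,dA\Big)<\infty .
\]
A subsequence of $F_r/\Theta$ converges locally uniformly to a function in $H^1$. The corresponding limit $F$ of $F_r$ belongs to $\Theta H^1\cap W^1$ and satisfies $F(0)=1$. This proves (i).

Finally, assume (iv). Both (i) and (iv) are conformally invariant, so we may suppose that $u(0)<\infty$. Then $\Theta(0)\ne0$, and $v_r(0)\le u(0)$ by Lemma \ref{L:comp}. So (v) holds, and hence (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:zeros}]
The assertion about subsequences follows from Lemma \ref{L:Hor}. The zeros of $f$ are the poles of $u_f$. Conversely, the poles of a solution $u$ are the zeros of a Blaschke product $B$ with $u\ge1/|B|$. By Theorem \ref{THM:inner} they form a subsequence of a zero sequence, and hence a zero sequence.
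\end{proof}

\subsection{Unions of zero sets}
We need singular measures $\mu\ge0$ of arbitrarily large mass with $|\nabla P(\mu)|\le\rho$. They can be obtained from covering maps, a device used in \cite{AAN} and \cite{LN}. Let $\Phi$ be a universal covering map of $\D$ onto $\{\Re w>0\}\setminus(\mathbb Z+i\mathbb Z)$ with $\Re\Phi(0)$ as large as we please. Bloch's Theorem gives $\|\Phi\|_*\lesssim1$. Almost every radial limit of $\Phi$ is a finite boundary point of the image, and each lattice point is attained only on a null set. So $\Re\Phi$ is the Poisson integral of a singular measure, and a fixed multiple of this measure will do.

\begin{proof}[Proof of Theorem \ref{THM:generic}]
For $K\in\mathbb N$, let $\mathcal O_K$ be the set of analytic functions $F$ in $\D$ with $F(0)\ne0$ and the following property. There are $r<1$, a finite Blaschke product $B$ whose zeros are among those of $F$, and a positive harmonic function $h$ in $\D$, such that
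\[
|\nabla h|\le\rho,\qquad h(0)>K,\qquad h|B|<1\ \text{ on } r\T .
\]
By Hurwitz's Theorem, $\mathcal O_K$ is open for locally uniform convergence.

\proofpart{1}{Uniqueness sets}
Let $F\in\bigcap_K\mathcal O_K$, and let $g\in W^1$ vanish on the zeros of $F$. Lemma \ref{L:sub}(i), applied to the solution $1+h$, gives
\[
K|g(0)|\le m_r(|g|)+m_r(|g/B|)+Vg(0)\le2\|g\|_{H^1}+Vg(0)
\]
for every $K$. Hence $g(0)=0$. Repeating the argument with $g/z$, $g/z^2,\dots$, we get $g=0$.

\proofpart{2}{Density}
Fix $K$, $\varepsilon>0$ and polynomials $p_1,p_2$ which do not vanish at $0$. Let $R$ bound $|p_1|$ and $|p_2|$ in $\D$. Take $\mu$ as above with $\mu(\T)>K$, and put $h(z)=P(\mu)(sz)$. Since $\mu$ is singular, $\int_\T\sqrt h\,dm\to0$ as $s\to1$. We can therefore fix $s<1$ and a polynomial $q$ such that
\[
|q|>R\sqrt h\ \text{ on }\T,\qquad\|q\|_{H^1}<\varepsilon .
\]
Let $f_j=p_j+z^nq$. As $n\to\infty$, we have $\|f_j-p_j\|_{W^1}\to2\pi\|q\|_{H^1}<2\pi\varepsilon$.

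Let $d$ be the degree of $q$, and put $q^*(z)=z^d\conj{q(1/\conj z)}$ and $f_j^*(z)=z^{n+d}\conj{f_j(1/\conj z)}$. For large $n$ these are polynomials, and $f_j\to p_j$ and $f_j^*\to q^*$ locally uniformly in $\D$. Let $B_j$ be the Blaschke factor of $f_j$. The function $f_j/B_j$ is outer and has the same modulus as $f_j^*$ on $\T$, so $|B_jf_j^*|\le|f_j|$ in $\D$. Fix $r<1$ such that $|q^*|>R\sqrt h$ on $r\T$. Then $|B_j|\sqrt h<1$ on $r\T$ for large $n$, and so $f_1f_2\in\mathcal O_K$.

\proofpart{3}{Conclusion}
By Step 2, the set $\{(f_1,f_2):f_1f_2\in\mathcal O_K\}$ is open and dense in $W^1\times W^1$. So is the set of pairs without common zeros in a given closed subdisc. Baire's Theorem and Step 1 give the first assertion of (i), and with it $[f_1]\cap[f_2]=\{0\}$. The Blaschke factors $B_1,B_2$ of such a pair are not cyclic for $L$, by Theorem \ref{THM:inner}. If $g\in W^1$ annihilates $L^n(B_1+B_2)$ for all $n\ge0$, then $g(B_1+B_2)\in B_1B_2H^1$. As $B_1$ and $B_2$ have no common zeros, $g$ vanishes on the zeros of both, so $g=0$.

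Taking $p_1=p_2$ in Step 2, we see that $\{f:f^2\in\mathcal O_K\}$ is open and dense in $W^1$. Let $f$ lie in all these sets, and let $g\in W^1\cap H^\infty$ vanish on the zeros of $f$. Then $g^2\in W^1$ vanishes on the zeros of $f^2$, and $g=0$ by Step 1. This proves (ii).
\end{proof}

\end{document}
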